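\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}

\title{Equidistribution towards higher bifurcation currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\pu}{{\mathbb{P}^1}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\hf}{\widehat{f}}
\newcommand{\hT}{\widehat{T}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Mis}{Mis}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diam}{diam}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\begin{document}

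\begin{abstract}
Consider a holomorphic family of rational maps with $k$ marked points, whose bifurcation currents are $T_1,\dots,T_k$. We prove that the parameters at which these points fall transversely onto repelling cycles, with prescribed large preperiods and periods, have at least the density predicted by $T_1\wedge\dots\wedge T_k$. When the family is algebraic, we deduce that the subvarieties defined by $k$ preperiodicity relations equidistribute towards this current, whatever the relative sizes of the preperiods and periods. For a single active point, algebraicity is not needed. For two critical points, an example shows that it cannot be dropped.
\end{abstract}

\maketitle

\section*{Introduction}

Consider a holomorphic family $(f_\la)_{\la\in\La}$ of rational maps of degree $d\geq2$ over a connected complex manifold, together with $k\leq\dim\La$ marked points, that is, holomorphic maps $a_1,\dots,a_k:\La\to\pu$. Critical points are the main example, but we do not assume that the $a_j$ are critical. Each $a_j$ has a bifurcation current $T_j$, and we put $T=T_1\wedge\dots\wedge T_k$.

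For critical points, Dujardin \cite[Thm 0.1]{supports} proved that $\supp(T)$ is accumulated by parameters at which the $a_j$ fall transversely onto repelling cycles. In his proof the cycles lie in an auxiliary Cantor repeller, and the resulting parameters are not counted. He asked in \cite{survey} whether the subvarieties of codimension $k$ on which the $a_j$ are preperiodic equidistribute towards $T$. We answer this question here.

Let $n=(n_j)$ and $m=(m_j)$ be $k$-tuples of integers with $0\leq m_j<n_j$, and put $\abs n=\sum n_j$. Consider the equations
\begin{equation}\label{eq:per}
f_\la^{n_j}(a_j(\la))=f_\la^{m_j}(a_j(\la)),\qquad 1\leq j\leq k.
\end{equation}
We let $[\Per(n,m)]$ be the current of integration on the \emph{proper part} of their intersection. By this we mean the sum of the components of codimension exactly $k$, counted with their intersection multiplicities. We let $\Mis(n,m)$ be the set of solutions at which the $k$ equations have independent differentials and the $k$ periodic points $f_\la^{m_j}(a_j(\la))$ are repelling. At these parameters the $a_j$ fall transversely onto repelling cycles in the sense of \cite{supports}. Clearly $[\Mis(n,m)]\leq[\Per(n,m)]$.

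For positive currents of bidegree $(k,k)$, we write $\liminf S_\nu\geq S$ if $\liminf\langle S_\nu,\Phi\rangle\geq\langle S,\Phi\rangle$ for all forms $\Phi=\varphi\,\pi^*\mathrm{vol}$. Here $\pi$ consists of the last $\dim\La-k$ coordinates of an arbitrary holomorphic chart, and $\varphi\geq0$ is continuous with compact support in that chart. For $k=\dim\La$ this means that $\liminf S_\nu(U)\geq S(U)$ for every open set $U$. For currents of locally bounded mass, it means that every cluster value dominates $S$.

Our first theorem holds in every holomorphic family.

\begin{thm}\label{thm:main}
Let $(f_\la)_{\la\in\La}$ be a holomorphic family of rational maps of degree $d\geq2$, with marked points $a_1,\dots,a_k$. When all the $m_j$ and all the $n_j-m_j$ tend to infinity, at arbitrary speeds,
$$\liminf\frac1{d^{\abs n}}[\Mis(n,m)]\geq T_1\wedge\dots\wedge T_k.$$
\end{thm}

In particular we obtain the following strengthening of \cite[Thm 0.1]{supports}.

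\begin{cor}\label{cor:support}
An open set which meets $\supp(T)$ also meets $\Mis(n,m)$ for all $(n,m)$ such that the $m_j$ and the $n_j-m_j$ are large enough.
\end{cor}

In the other direction, $\Mis(n,m)\subset\supp(T)$ by Buff and Epstein \cite{BE} (see \cite{Ga} for non-critical points). So these sets converge to $\supp(T)$ in the local Hausdorff topology.

The next theorem shows that the bound is sharp. We call the marked family \emph{algebraic} if $\La$ is quasi-projective and $f$ and all the marked points are given by morphisms. If the generic $f_\la$ has exceptional points, they sweep out a hypersurface $E\subset\La\times\pu$; otherwise we put $E=\emptyset$. Let
$$\delta(n_j,m_j)=d^{n_j}+(1-e_j)d^{m_j},$$
where $e_j\in\set{0,1,2}$ is the number of exceptional points of the generic $f_\la$ that are fixed by $f_\la^{n_j-m_j}$.

\begin{thm}\label{thm:equi}
Assume either that the marked family is algebraic, or that $k=1$ and $T\neq0$.
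\begin{enumerate}[(i)]
\item When all the $m_j$ and $n_j-m_j$ tend to infinity, both $d^{-\abs n}[\Mis(n,m)]$ and $d^{-\abs n}[\Per(n,m)]$ converge to $T$.
\item Suppose that the graphs of the $a_j$ avoid $E$. When $\min n_j\to\infty$, with no condition on $m$,
$$\frac{1}{\prod_j\delta(n_j,m_j)}[\Per(n,m)]\longrightarrow T.$$
\item Let $b_1,\dots,b_k$ be further marked points (algebraic in the algebraic case), none of which is exceptional for all $\la$. When $\min n_j\to\infty$, the proper part of $\bigcap_j\{f_\la^{n_j}(a_j(\la))=b_j(\la)\}$, divided by $d^{\abs n}$, converges to $T$.
\end{enumerate}
\end{thm}

The assumption in (ii) is void if the generic map has no exceptional point. It also holds for the finite critical points in the space of polynomials. By (i), asymptotically all of $\Per(n,m)$ is transverse and prerepelling. Item (iii) shows that, for algebraic families, the pluripolar set of excluded targets in \cite[Thm 0.3]{supports} reduces to the obvious one.

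Several cases were known. For $k=1$ and a critical point, (ii) was proved by Dujardin and Favre \cite{DF} under global assumptions on the family, and by Okuyama \cite{Ok} in any family when $m=0$. See \cite{CR} for (iii) with $k=1$ over number fields. For $k>1$, in the space of polynomials, iterated limits were computed in \cite{DF}. In the same space and for maximal $k$, equidistribution was obtained under restrictions on $(n,m)$ in \cite{FG, GV2}, and with combinatorial weights in \cite{GV3}. Gauthier, Okuyama and Vigny \cite{GOV} treated centers of hyperbolic components of disjoint type in the moduli space of rational maps. Over a number field and for $k=\dim\La$, the theorem of Yuan and Zhang \cite{YZ} applies to generic sequences of Galois orbits, but it does not count the solutions of \eqref{eq:per}. Unlike \cite{GV2, GOV}, we obtain no rate of convergence.

It is natural to ask whether equality always holds in Theorem \ref{thm:main}. The answer is no.

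\begin{thm}\label{thm:example}
Let $\Psi:\nn\to\nn$ be any function. There exist a holomorphic family of polynomials of degree $6$ over a bidisk, with two marked critical points, and a compact set $K$ of parameters, such that for infinitely many integers $m$
$$\#\big(K\cap\Mis((2m,2m),(m,m))\big)\geq\Psi(m).$$
\end{thm}

Our overall scheme, a lower bound from inverse branches matched by an upper bound on the degree, is the one used for periodic points in \cite{Ly, BD, DNT}. In parameter space the relevant maps are neither iterates nor proper. We obtain their inverse branches by a different route, from the plurisubharmonicity of the boundary distance in a Riemann domain. This gives a version in measure, at all large times, of the large scale condition of \cite{AGMV}. We also use the expansion of typical marked orbits. It was discovered by De Th\'elin, Gauthier and Vigny \cite{DGV}, and much finer results on typical parameters are due to Bianchi and He \cite{BH} and to Ji and Xie \cite{JX}. We reprove the small part that we need, because it has to be uniform in the family.

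Section \ref{sec:prel} contains preliminaries, and the inverse branches are constructed in \S\ref{sec:branches}. In \S\ref{sec:targets} we count the parameters at which the marked points hit moving targets. Theorem \ref{thm:main} is deduced in \S\ref{sec:main} by treating the periodic points as extra parameters. Theorems \ref{thm:equi} and \ref{thm:example} are proved in \S\ref{sec:equi} and \S\ref{sec:example}.

\section{Preliminaries on marked families}\label{sec:prel}

We normalize $dd^c$ by $dd^c\log\abs z=\delta_0$. On $\pu$ we use the metric $\abs{dz}/(1+\abs z^2)$, the chordal distance $[\cdot,\cdot]$ and the Fubini--Study form $\omega$ of mass $1$. The spherical derivative of $f$ is $f^\#$.

The measure of maximal entropy $\sigma_f$ has no atoms, and $d^{-n}(f^n)^*\delta_b\to\sigma_f$ for every non-exceptional point $b$ \cite{Ly, FLM}. A point is \emph{precritical} if its orbit contains a critical point, and \emph{postcritical} if it belongs to the orbit of a critical value. Exceptional points are postcritical.

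We refer to \cite[Chap.~III]{De} for products of currents with bounded potentials and for the Chern--Levine--Nirenberg (CLN) inequality. Such products give no mass to proper analytic subsets. A property holds for \emph{very general} $\la$ if it holds outside a countable union of such subsets.

\medskip

Write $\hf(\la,z)=(\la,f_\la(z))$ and $F_{j,n}(\la)=f_\la^n(a_j(\la))$. Over a ball in $\La$, choose holomorphic lifts $\tilde f_\la$ and $\tilde a_j$ to $\cc^2\setminus\set0$, and put
$$A_{j,n}=\tilde f^n(\tilde a_j)=(P_{j,n},Q_{j,n}),\qquad U_{j,n}=\log\norm{A_{j,n}},$$
so that $dd^cU_{j,n}=F_{j,n}^*\omega$. The function $g(\la,z)=\lim d^{-n}\log\|\tilde f_\la^n(Z)\|-\log\norm Z$, where $Z$ lifts $z$, is continuous and depends continuously on $\tilde f$. The current $\hT=\omega+dd^cg$ on $\La\times\pu$ is positive, and its slice over $\la$ is $\sigma_{f_\la}$. By definition (see \cite{DF}), $T_j=dd^cG_j$, where $G_j$ is the continuous psh function such that
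\begin{equation}\label{eq:green}
d^nG_j=U_{j,n}+g(\cdot,F_{j,n})\quad\text{for all }n\geq0.
\end{equation}

\medskip

Our induction will change the family, so we work with sequences of families. A \emph{system} on a complex manifold $\om$ of dimension $k$ consists of a family $(f_x)_{x\in\om}$ of degree $d$, marked points $a_1,\dots,a_k$, and further marked points $b_1,\dots,b_k$ called the targets. Its measure is $\mu=T_1\wedge\dots\wedge T_k$. A parameter $x$ is \emph{generic} if no $a_j(x)$ is precritical and no $b_j(x)$ is postcritical for $f_x$. Until the end of \S\ref{sec:targets} we assume the following.
\begin{quote}
(S) A sequence of systems on $\om$, indexed by $\nu$, converges locally uniformly to a system indexed by $\infty$, and $\mu_\infty$-almost every parameter is generic for the limit system.
\end{quote}
Then $\mu_\nu\to\mu_\infty$, since the potentials converge locally uniformly. We often omit the index $\nu$.

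All our statements are local. We may thus assume that the systems and their lifts converge uniformly near $\overline{\om}_5$, where $\om_t$ is the ball of radius $t$ in $\cc^k$. The Euclidean K\"ahler form is $\beta$. The letters $C$, $c$ denote positive constants which are independent of $\nu$ and of the times. Fix $M\geq2$ such that $f_x^\#\leq M$ throughout. On $\om_5$ we have $\abs{U_{j,n}}\leq Cd^n$, and the chain rule gives
\begin{equation}\label{eq:chain}
\Big|\norm{dF_{j,n+1}}-f^\#(F_{j,n})\norm{dF_{j,n}}\Big|\leq C,\qquad \norm{dF_{j,n}}\leq CM^n.
\end{equation}

If $h$ is a difference of bounded psh functions on $\om_3$, let $\norm h_*$ be the infimum of $\norm{u_1}_\infty+\norm{u_2}_\infty$ over the decompositions $h=u_1-u_2$. Put $\tau(h)=\min(\max(h,0),1)$. Since $\max(u_1-u_2,0)=\max(u_1,u_2)-u_2$, we have $\norm{\max(h,0)}_*\leq2\norm h_*$ and $\norm{\tau(h)}_*\leq C(1+\norm h_*)$. The following lemma is a form of the regularization used in \cite{DGV, BH}.

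\begin{lem}\label{lem:compare}
Let $0\leq h\leq1$ be as above. For each $j$, let $S_j$ be either $T_j$ or $d^{-N}F_{j,N}^*\omega$. Then
$$\int_{\om_1}h\,d\mu\leq\int_{\om_2}h\,S_1\wedge\dots\wedge S_k+Cd^{-N}(1+\norm h_*).$$
\end{lem}

\begin{proof}
Let $0\leq\chi\leq1$ be smooth, supported in $\om_2$ and equal to $1$ on $\om_1$. The function $H=\max(h+\chi-1,0)$ has compact support in $\om_2$. It satisfies $\mathbf 1_{\om_1}h\leq H\leq h$ and $\norm H_*\leq C(1+\norm h_*)$. Replace the $T_j$ by the $S_j$ in $\int H\,d\mu$, one at a time. By \eqref{eq:green}, each replacement changes the integral by
$$\int H\,dd^c\gamma\wedge S=\int\gamma\,dd^cH\wedge S,$$
where $\abs\gamma\leq Cd^{-N}$ and $S$ is a product of $k-1$ currents with potentials bounded by $C$. We conclude by CLN.
\end{proof}

\section{Inverse branches of definite size}\label{sec:branches}

In this section all the marked points are iterated the same number $N$ of times. We set
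$$D=d^N,\qquad F=(F_{1,N},\dots,F_{k,N}):\om\to(\pu)^k,\qquad \rho_{j,N}(x)=(f_x^N)^\#(a_j(x)).$$
Let $\kappa=\omega_1+\dots+\omega_k$ be the product K\"ahler form on $(\pu)^k$, and $B(y,r)$ the product of the spherical disks of radius $r$ centered at the $y_j$. An \emph{inverse branch} on a polydisk $B$ is a holomorphic map $\psi:B\to\om$ with $F\circ\psi=\mathrm{id}$. Distinct branches on $B$ have disjoint images. By \eqref{eq:green},
\begin{equation}\label{eq:pullback}
D\,\psi^*T_j=\omega_j+dd^cg(\psi(z),z_j).
\end{equation}

\begin{prop}\label{prop:branches}
For every $\e>0$ there exist a finite cover of $(\pu)^k$ by polydisks $B_\alpha$ and a constant $C_\e$ with the following property. For all large $\nu$ and $N$, there are collections $\mathcal B_\alpha$ of inverse branches on $B_\alpha$, with $\sum_\alpha\#\mathcal B_\alpha\leq C_\e D^k$, such that:
\begin{enumerate}[(1)]
\item if $\psi\in\mathcal B_\alpha$, then $\diam\psi(B_\alpha)\leq D^{-1/4}$, and $\rho_{j,N}\geq D^{1/6}$ on $\psi(B_\alpha)$ for every $j$;
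\item outside a set of $\mu$-measure at most $\e$, every $x\in\om_1$ lies in the image of a branch of $\mathcal B_\alpha$, for each $\alpha$ such that $F(x)\in B_\alpha$.
\end{enumerate}
\end{prop}

We need three lemmas. The first one follows the idea of \cite{DGV}.

\begin{lem}\label{lem:expansion}
For every $\e>0$, we have $\mu(\om_1\cap\{\rho_{j,N}<D^{1/5}\})\leq\e$ for all large $\nu$ and $N$.
\end{lem}

\begin{proof}
Fix $j$ and let $\xi_i=\norm{dF_{j,i}}$. With $A_{j,i}=(P,Q)$, the function
$$\ell_i:=\tfrac12\log(1+\xi_i^2)=\tfrac12\log\big(\norm{A_{j,i}}^4+\norm{Q\,dP-P\,dQ}^2\big)-2U_{j,i}$$
satisfies $\norm{\ell_i}_*\leq Cd^i$. The function $h=\tau(2+\frac i4\log d-\ell_i)$ equals $1$ where $\xi_i\leq d^{i/4}$ and vanishes where $\xi_i\geq e^2d^{i/4}$.

Choose $\gamma>0$ with $M^{2\gamma}\leq d^{1/4}$, and let $s=\lfloor\gamma i\rfloor$. On $\set{h>0}$, \eqref{eq:chain} gives $\xi_{i+s}\leq CM^sd^{i/4}$, hence $d^{-i-s}F_{j,i+s}^*\omega\leq Cd^{-i/4}\beta$. We apply Lemma \ref{lem:compare} at time $i+s$, replacing only $T_j$, and get
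$$\mu\big(\om_1\cap\{\xi_i\leq d^{i/4}\}\big)\leq Cd^{-i/4}+Cd^{-\gamma i}.$$
So if $i_0$ is large, then outside a set of measure $\e/2$ we have $\xi_i>d^{i/4}$ for all $i\geq i_0$. At such a point, \eqref{eq:chain} yields $f^\#(F_{j,i})\geq(1-Cd^{-i/4})\xi_{i+1}/\xi_i$ for $i\geq i_0$. Increasing $i_0$ if necessary, we obtain for $N\geq i_0$
$$\rho_{j,N}\geq\rho_{j,i_0}\frac{\xi_N}{2\xi_{i_0}}\geq cM^{-i_0}\rho_{j,i_0}D^{1/4}.$$
Finally, as $\nu\to\infty$, $\rho_{j,i_0}$ converges uniformly to a function which is positive $\mu_\infty$-a.e., by (S). So there is $c'>0$ such that $\mu_\nu(\om_1\cap\{\rho_{j,i_0}\leq c'\})\leq\e/2$ for large $\nu$. The lemma follows.
\end{proof}

Let $\Jac$ be the modulus of the Jacobian of $F$ for the Euclidean and spherical metrics. We have
$$\Jac=\abs J e^{-2\sum_jU_{j,N}},\qquad\rho_{j,N}=\abs{W_j}\norm{\tilde a_j}^2e^{-2U_{j,N}},$$
where $J=\det(Q_{j,N}dP_{j,N}-P_{j,N}dQ_{j,N})_j$ and $W_j=D^{-1}\det(\tilde f^N)'(\tilde a_j)$ are holomorphic.

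\begin{lem}\label{lem:jac}
$\mu(\om_1\cap\{\Jac\leq e^{-N}\})\leq C/N$.
\end{lem}

\begin{proof}
Let $h=\tau(-N^{-1}\max(\log\Jac,-N))$. The formula for $\Jac$ gives $\norm h_*\leq CD/N$. On $\set{h>0}$ we have $\Jac\leq1$, so $\bigwedge_jF_{j,N}^*\omega\leq C\beta^k$ there. Apply Lemma \ref{lem:compare}, replacing all the $T_j$.
\end{proof}

Now set
$$v=\log\Jac+\sum_j\log\rho_{j,N},\qquad U=4\sum_jU_{j,N}.$$
Then $v\leq CN$ and $\abs U\leq CD$. The function $v+U$ is psh or identically $-\infty$, and $\set{v=-\infty}$ is the zero set of $JW_1\cdots W_k$. The next lemma is the key step.

\begin{lem}\label{lem:radius}
For every $\e>0$ there exists $r>0$ such that the following holds for large $N$. Outside a set of $\mu$-measure at most $\e$, every $x\in\om_1$ with $v(x)>-N$ lies in the image of an inverse branch $B(F(x),r)\to\om_4\cap\set{v>-\infty}$.
\end{lem}

\begin{proof}
We may assume that $v\not\equiv-\infty$. On each factor $\pu$ choose one of the coordinates $z$ and $1/z$. Let $X$ be the set of points of $\om_4$ where $v>-\infty$ and $F$ is finite in these coordinates. It is the complement of a hypersurface in a ball, hence a Stein manifold, and $F:X\to\cc^k$ is a local biholomorphism. For $x\in X$, let $R(x)$ be the radius of the largest Euclidean ball centered at $F(x)$ which carries an inverse branch with values in $X$ passing through $x$. It is finite by Liouville's theorem.

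We will prove that for $L\geq1$,
\begin{equation}\label{eq:goal}
\mu\big(\om_1\cap X\cap\{v>-N,\ R\leq e^{-2L}\}\big)\leq C/L+C/D.
\end{equation}
This implies the lemma, with $r=ce^{-2L}$ and $L$ large. Indeed, for one of the $2^k$ choices of coordinates, $F(x)$ lies in the closed unit polydisk, near which the two metrics are comparable.

\medskip

\emph{Step 1: three properties of $R$.} By Oka's theorem, in a Stein Riemann domain over $\cc^k$, minus the logarithm of the boundary distance is psh \cite[\S5.4]{Ho}. So $u=-\log R$ is psh on $X$.

Next, in the local coordinates given by $F$, the function $R$ is $1$-Lipschitz and
\begin{equation}\label{eq:eikonal}
\abs{\nabla R}=1\quad\text{almost everywhere.}
\end{equation}
Indeed, the maximal branch $\psi$ through $x$ fails to extend near some boundary point $\zeta$ of its ball. Hence $R(\psi(z))\leq\abs{z-\zeta}$ on the radius $[F(x),\zeta)$, with equality at $F(x)$.

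Finally, we claim that
\begin{equation}\label{eq:ift}
R\geq e^{2v-CN}\quad\text{on }X\cap\om_3.
\end{equation}
The quantities $\norm{dF}$ and $\rho_{j,N}$ are at most $e^{CN}$. So is the Lipschitz constant of $\rho_{j,N}=\prod_{i<N}f^\#(F_{j,i})$. It follows that the numbers $\rho_{j,N}(x)$ and the least singular value of $dF(x)$ are at least $e^{v(x)-CN}$. Rotate each factor $\pu$ so that $F(x)=0$. By Cauchy's estimates, the second derivatives of $F$ are at most $e^{CN}$ on the ball of radius $e^{-CN}$ about $x$. Hence, for a larger $C$, on the ball of radius $e^{v(x)-CN}$ about $x$ the map $F$ is injective and the $\rho_{j,N}$ do not vanish. Moreover, the image of this ball contains a spherical ball of radius $e^{2v(x)-C'N}$ about $F(x)$. Since the Euclidean metric dominates the spherical one, \eqref{eq:ift} follows.

\medskip

\emph{Step 2: a volume estimate.} Let $r_0=e^{-L}$ and $\theta(t)=\frac12\log(1+r_0^2e^{2t})$. The function
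$$p=\theta(u)=\tfrac12\log(1+r_0^2/R^2)$$
is psh and non-negative on $X$, and $dd^cp\geq\theta''(u)\,du\wedge d^cu$. By \eqref{eq:eikonal}, almost everywhere on $\set{R\leq r_0}$,
$$\theta''(u)\abs{\nabla u}^2=\frac{2r_0^2}{(R^2+r_0^2)^2}\geq\frac1{2r_0^2}.$$
As $\kappa$ is dominated by the Euclidean form, we get
\begin{equation}\label{eq:tube}
dd^cp\wedge F^*\kappa^{k-1}\geq c\,r_0^{-2}\,\mathbf 1_{\set{R\leq r_0}}F^*\kappa^k\quad\text{on }X.
\end{equation}

By \eqref{eq:ift} and $v\leq CN$, there is a constant $C_1$, independent of $L$, such that $p\leq C_1N-2v$ on $X\cap\om_3$. So the psh function $p+3(v+U)$ is bounded above by $CD$, and it extends to a psh function on $\om_3$. For $0\leq t\leq t_1:=(C_1+3)N$, the function
$$w_t=\max\big(p+3(v+U),\ 3U-3t\big)$$
is psh on $\om_3$, with $\abs{w_t}\leq CD$. On the open set $X\cap\om_3\cap\set{v>-t}$ it equals $p+3(v+U)$, so $dd^cw_t\geq dd^cp$ there. By CLN, $dd^cw_t\wedge F^*\kappa^{k-1}$ has mass at most $CD^k$ on $\om_2$. Together with \eqref{eq:tube} this gives
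\begin{equation}\label{eq:volume}
\int_{\om_2\cap X\cap\set{v>-t_1,\ R\leq r_0}}F^*\kappa^k\leq Cr_0^2D^k.
\end{equation}

\medskip

\emph{Step 3: from the volume to $\mu$.} Let $\tilde p=w_N-\max(3(v+U),3U-3N)$, so that $\norm{\tilde p}_*\leq CD$. On $X\cap\om_3$,
$$\tilde p=\max(p+3v,-3N)-\max(3v,-3N).$$
Thus $0\leq\tilde p\leq p$, and $\tilde p=p$ where $v>-N$. If $\tilde p>0$, then $p+3v>-3N$, hence $v>-t_1$.

Put $h=\tau(\tilde p/L)$, so that $\norm h_*\leq C(1+D/L)$. This function equals $1$ on the set appearing in \eqref{eq:goal}, because $p\geq\log(r_0/R)\geq L$ there. It is at most $1/L$ on $\set{R>r_0}$. By \eqref{eq:volume} and CLN,
$$D^{-k}\int_{\om_2}h\,F^*\kappa^k\leq C/L+Cr_0^2\leq C'/L.$$
Now \eqref{eq:goal} follows from Lemma \ref{lem:compare}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:branches}]
By the three lemmas, there is a small $r>0$ with the following property for large $\nu$ and $N$. There is a set $Y\subset\om_1$, with $\mu(\om_1\setminus Y)\leq\e/2$, such that every $x\in Y$ satisfies $\rho_{j,N}(x)\geq D^{1/5}$ for all $j$ and lies in the image of a branch $B(F(x),r)\to\om_4\cap\set{v>-\infty}$.

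Cover $(\pu)^k$ by finitely many polydisks $B_\alpha=B(y_\alpha,\eta r)$, where $\eta\leq1/4$ is chosen below, and put $B^*_\alpha=B(y_\alpha,r/2)$. Consider the branches $\psi:B^*_\alpha\to\om_4\cap\set{v>-\infty}$ such that $\psi(B_\alpha)$ meets $Y$. Their restrictions to $B_\alpha$ satisfy (2) at every point of $Y$. Their number is at most $C_\e D^k$, because their images are disjoint for each $\alpha$ and $\int_{\om_4}F^*\kappa^k\leq CD^k$.

Let $\psi$ be such a branch, and rotate so that $y_\alpha=0$. Then
$$\norm{A_{j,N}\circ\psi}^2=\abs{Q_{j,N}\circ\psi}^2(1+\abs{z_j}^2),$$
and neither $Q_{j,N}\circ\psi$ nor $W_j\circ\psi$ vanishes. So on $B_\alpha^*$ the non-negative function $N\log M-\log\rho_{j,N}\circ\psi$ differs by at most $C$ from a positive pluriharmonic function. At some point of $B_\alpha$ it is at most $N\log M$. Choose $\eta$ small in terms of $M$, $d$ and $k$. By Harnack's inequality, the oscillation of $\log\rho_{j,N}\circ\psi$ on $B_\alpha$ is then at most $\frac1{30}\log D$ for large $N$. Hence $\rho_{j,N}\geq D^{1/6}$ on $\psi(B_\alpha)$.

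It remains to bound the diameters. By Cauchy's estimates and CLN, with constants which now depend on $\e$,
$$\sum_\psi\big(\diam\psi(B_\alpha)\big)^2\leq C\sum_\psi\int_{B^*_\alpha}\psi^*\beta\wedge\kappa^{k-1}\leq C\int_{\om_4}\beta\wedge F^*\kappa^{k-1}\leq CD^{k-1}.$$
So at most $CD^{k-1/2}$ branches have $\diam\psi(B_\alpha)>D^{-1/4}$, and we discard them. By \eqref{eq:pullback} and CLN, $\mu(\psi(B_\alpha))\leq CD^{-k}$ for each branch. We have therefore lost a set of measure at most $CD^{-1/2}$, which is less than $\e/2$ for large $N$.
\end{proof}

\section{Hitting moving targets}\label{sec:targets}

We now allow the marked points to be iterated for unrelated lengths of time. The idea is to stop shortly before the smallest of these times and to use an inverse branch as a new parameter space. There the family is almost constant, so at least one equation can be solved explicitly.

\begin{thm}\label{thm:count}
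Assume (S), and let $n=n(\nu)$ be $k$-tuples with $\min n_j\to\infty$. Let $X_\nu$ be the set of transverse solutions $x\in\om$ of the equations $F_{j,n_j}(x)=b_j(x)$, $1\leq j\leq k$, for the $\nu$-th system, such that $\rho_{j,n_j}(x)>1$ for all $j$. Then for every continuous function $\varphi\geq0$ with compact support,
$$\liminf_{\nu\to\infty}\frac1{d^{\abs n}}\sum_{x\in X_\nu}\varphi(x)\geq\int\varphi\,d\mu_\infty.$$
\end{thm}

\begin{proof}
We use induction on $k$. For $k=0$, $\om$ is a point and there is nothing to prove. Let $k\geq1$. By a partition of unity we may assume that $0\leq\varphi\leq1$ and that $K=\supp\varphi\subset\om_1$. Passing to a subsequence and reordering, we may assume that for some $s\geq1$ the difference $n_j-n_1$ is a constant $i_j\geq0$ when $j\leq s$, and tends to $+\infty$ when $j>s$.

Fix $\e>0$. Let $(B_\alpha)$ and $C_\e$ be given by Proposition \ref{prop:branches}. Let $(\theta_\alpha)$ be a continuous partition of unity with $\supp\theta_\alpha\Subset B_\alpha$, and put $\eta=\e/C_\e$.

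\medskip

\emph{Step 1: choice of the stopping time.} For the limit system, define probability measures on $(\pu)^k$ by
$$\Sigma_x=\sigma_{f_x}^{\otimes k},\qquad\Sigma_{x,l}=\bigotimes_{j\leq s}d^{-l-i_j}(f_x^{l+i_j})^*\delta_{b_j(x)}\otimes\sigma_{f_x}^{\otimes(k-s)}.$$
If $x$ is generic, then $\Sigma_{x,l}\to\Sigma_x$ as $l\to\infty$. By Egorov's theorem there are an integer $l\geq1$ and a compact set $K_0\subset K$ of generic parameters such that $\mu_\infty(K\setminus K_0)<\e$ and
\begin{equation}\label{eq:egorov}
\Sigma_{x,l}(\theta_\alpha)\geq\Sigma_x(\theta_\alpha)-\eta\quad\text{for all }x\in K_0\text{ and all }\alpha.
\end{equation}
Since $\mu_\nu\to\mu_\infty$, we can choose neighborhoods $V_\nu$ shrinking to $K_0$ so slowly that $\mu_\nu(K\setminus V_\nu)\leq2\e$ for large $\nu$.

Apply Proposition \ref{prop:branches} with $N=n_1-l$, and keep only the branches whose image meets $V_\nu$. For large $\nu$ we get
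\begin{equation}\label{eq:cover}
\sum_{\alpha,\psi}\int_{\psi(B_\alpha)}\varphi\cdot(\theta_\alpha\circ F)\,d\mu_\nu\geq\int\varphi\,d\mu_\nu-3\e.
\end{equation}

\medskip

\emph{Step 2: counting in one branch.} We claim that for large $\nu$, every remaining branch $\psi\in\mathcal B_\alpha$ satisfies
\begin{equation}\label{eq:claim}
d^{kN-\abs n}\sum_{z\in\psi^{-1}(X_\nu)}\varphi(\psi(z))\theta_\alpha(z)\geq d^{kN}\int_{\psi(B_\alpha)}\varphi\cdot(\theta_\alpha\circ F)\,d\mu_\nu-2\eta.
\end{equation}
If not, along a subsequence there are a fixed $\alpha$ and branches $\psi=\psi_\nu$ which violate \eqref{eq:claim} and converge uniformly to a constant $x_0\in K_0$. Let $f_0$ be the map of the limit system at $x_0$. By \eqref{eq:pullback}, the right-hand side of \eqref{eq:claim} tends to $\varphi(x_0)\Sigma_{x_0}(\theta_\alpha)-2\eta$.

In the coordinate $z\in B_\alpha$, our equations read
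$$f_{\psi(z)}^{n_j-N}(z_j)=b_j(\psi(z)),\qquad1\leq j\leq k.$$
Write $z=(z',z'')\in B'\times B''=B_\alpha$, with $z'=(z_1,\dots,z_s)$. The first $s$ equations converge to $f_0^{l+i_j}(z_j)=b_j(x_0)$, and the roots of these are simple because $x_0$ is generic. Let $\zeta\in B'$ be a solution of the $s$ limit equations. For large $\nu$, the solution set of the first $s$ equations near $\set\zeta\times B''$ is a holomorphic graph $z'=\gamma_\nu(z'')$, with $\gamma_\nu\to\zeta$ uniformly. Along this graph their Jacobian with respect to $z'$ does not vanish. Different $\zeta$ give disjoint graphs.

On $B''$ consider the system with family $f_{\psi(\gamma_\nu(z''),z'')}$, marked points $z_j$ and targets $b_j\circ\psi(\gamma_\nu(z''),z'')$, for $j>s$. It converges to the system with constant family $f_0$, marked points $z_j$ and constant targets $b_j(x_0)$. The measure of this limit system is $\sigma_{f_0}^{\otimes(k-s)}$. The targets are not postcritical and the precritical points of $f_0$ are countable, so (S) holds. We may therefore apply the induction hypothesis, with the times $n_j-N\to\infty$.

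For large $\nu$, each solution $z''$ that it provides gives a point $x=\psi(\gamma_\nu(z''),z'')$ of $X_\nu$. Indeed, transversality holds by construction. Moreover
$$\rho_{j,n_j}(x)=\rho_{j,N}(x)\,(f_x^{n_j-N})^\#(z_j).$$
The first factor is at least $d^{N/6}$. The second one is larger than $1$ for $j>s$, and tends to a positive limit for $j\leq s$.

Use the test functions $\max(\varphi(x_0)\theta_\alpha(\zeta,\cdot)-t,0)$, which for $t>0$ and large $\nu$ are bounded by the restriction of $(\varphi\circ\psi)\theta_\alpha$ to the graph. Letting $t\to0$ and summing over $\zeta$, we find that the lower limit of the left-hand side of \eqref{eq:claim} is at least $\varphi(x_0)\Sigma_{x_0,l}(\theta_\alpha)$. By \eqref{eq:egorov} this is a contradiction, and the claim is proved.

\medskip

\emph{Step 3: conclusion.} Divide \eqref{eq:claim} by $d^{kN}$ and sum over $\alpha$ and $\psi$. On the left, each $x\in X_\nu$ receives a total weight of at most $d^{-\abs n}\varphi(x)$. There are at most $C_\e d^{kN}$ terms, so \eqref{eq:cover} gives, for large $\nu$,
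$$d^{-\abs n}\sum_{x\in X_\nu}\varphi(x)\geq\int\varphi\,d\mu_\nu-3\e-2\eta C_\e=\int\varphi\,d\mu_\nu-5\e.$$
Since $\e$ is arbitrary, the theorem follows.
\end{proof}

\section{Landing on repelling cycles}\label{sec:main}

We return to a fixed family over $\La$. To treat all the statements of the introduction together, we impose on each $a_j$ a sequence of conditions of one of the following two types. Each condition defines a divisor $H_j$ in $\La$, unless it holds identically, and has a weight $\delta_j$.
\begin{enumerate}[(A)]
\item $(\la,F_{j,t_j}(\la))\in\Delta_j$, with $t_j\to\infty$. Here $\Delta_j$ is a fixed effective divisor in $\La\times\pu$, finite of degree $q_j\geq1$ over $\La$, which has no component in $E$. The weight is $\delta_j=q_jd^{t_j}$.
\item $F_{j,n_j}=F_{j,m_j}$, with $m_j\to\infty$ and $n_j-m_j\to\infty$. The weight is $\delta_j=d^{n_j}+d^{m_j}\sim d^{n_j}$.
\end{enumerate}
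Let $[Z]$ be the proper part of $H_1\cap\dots\cap H_k$, and $\delta=\prod_j\delta_j$. Theorem \ref{thm:main} is the second assertion of the next proposition.

\begin{prop}\label{prop:lower}
In every holomorphic family, $\liminf\delta^{-1}[Z]\geq T$. If all the conditions are of type (B), then $\liminf\delta^{-1}[\Mis(n,m)]\geq T$.
\end{prop}

The following lemma handles the multiplicities in type (A).

\begin{lem}\label{lem:pc}
If $b$ is not exceptional for $f$, the mass that $d^{-l}(f^l)^*\delta_b$ gives to the postcritical set tends to $0$ as $l\to\infty$.
\end{lem}

\begin{proof}
An infinite critical orbit contains at most one point of $f^{-l}(b)$. So the number of distinct postcritical points in $f^{-l}(b)$ is bounded independently of $l$. The largest atom of $d^{-l}(f^l)^*\delta_b$ tends to $0$, because the limit $\sigma_f$ has no atoms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
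We may assume that $T\neq0$. Then no $a_j$ is persistently preperiodic. So at some parameter all the $a_j$ have infinite orbits, and these orbits meet the critical set only finitely many times. Replacing $a_j$ by an iterate $f^i(a_j)$ multiplies $T_j$ by $d^i$ and shifts the times by $i$, which does not affect the statement. We may therefore assume that no $a_j(\la)$ is precritical for very general $\la$.

Fix $\e>0$ and a form $\Phi=\varphi\,\pi^*\mathrm{vol}$ as in the introduction. Let $I$ be the set of indices of type (B).

\medskip

\emph{Step 1: localization.} Let $\la_0$ be very general and $j\notin I$. The fiber of $\Delta_j$ over $\la_0$ contains no exceptional point. For every $l$, over a neighborhood of $\la_0$, the divisor $(\hf^l)^*\Delta_j$ is a sum of disjoint graphs with multiplicities. By Lemma \ref{lem:pc} we can choose $l$, a ball $B\ni\la_0$, and some of these graphs $b_{j,i}:B\to\pu$, of multiplicities $q_{j,i}$, such that no $b_{j,i}(\la_0)$ is postcritical and
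\begin{equation}\label{eq:weights}
\sum_iq_{j,i}\geq(1-\e)q_jd^l\qquad(j\notin I).
\end{equation}
Then $b_{j,i}(\la)$ is not postcritical for very general $\la\in B$.

The balls $B$ cover a set of full measure for $T$. By a partition of unity, it is enough to prove that
\begin{equation}\label{eq:local}
\liminf\delta^{-1}\langle[Z],\Phi\rangle\geq(1-\e)^k\langle T,\Phi\rangle
\end{equation}
when $\varphi$ is supported in one of them, and likewise for $\Mis(n,m)$.

\medskip

\emph{Step 2: adding the periodic points to the parameters.} Consider a slice $B_y=B\cap\pi^{-1}(y)$, which has dimension $k$. For almost every $y$, at a very general point of $B_y$ no $a_j$ is precritical and no $b_{j,i}$ is postcritical. Fix such a $y$, and choose one graph $b_{j,i(j)}$ for each $j\notin I$. On the manifold $B_y\times(\pu)^I$, with coordinates $(\la,w)$, consider the $k+\#I$ equations
\begin{equation}\label{eq:extended}
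\begin{aligned}
&f_\la^{t_j-l}(a_j(\la))=b_{j,i(j)}(\la)&&(j\notin I),\\
&f_\la^{m_j}(a_j(\la))=w_j,\qquad f_\la^{n_j-m_j}(w_j)=w_j&&(j\in I).
\end{aligned}
\end{equation}
They come from a single system. Its marked points are the $a_j$ and the $w_j$, and its targets are the right-hand sides. All the times tend to infinity. A very general $(\la,w)$ is generic, so the constant sequence formed by this system satisfies (S).

The measure of the system is $\bigwedge_jT_j\wedge\bigwedge_{j\in I}\hT(\la,w_j)$. Its projection to $B_y$ is $T|_{B_y}$, because $T|_{B_y}$ has top degree and $\hT$ has mass $1$ on vertical fibers. (This is Fubini's theorem for the smooth approximants, and it passes to the limit by uniform convergence of the potentials.)

Apply Theorem \ref{thm:count} with the test function $\varphi(\la)$. Each solution $(\la,w)$ that it provides is determined by $\la$. The point $w_j=F_{j,m_j}(\la)$ is periodic, and it is repelling since $(f_\la^{n_j-m_j})^\#(w_j)>1$. Eliminating $w$, we see that $\la$ is a transverse solution in $B_y$ of
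$$F_{j,t_j-l}=b_{j,i(j)}\quad(j\notin I),\qquad F_{j,n_j}=F_{j,m_j}\quad(j\in I).$$
So $\la$ is a smooth point of $Z$, of multiplicity $\prod_{j\notin I}q_{j,i(j)}$, at which $Z$ is transverse to $B_y$. If all the indices lie in $I$, then $\la\in\Mis(n,m)$.

Different choices of graphs give different parameters $\la$. Summing over these choices and using \eqref{eq:weights}, we obtain
$$\liminf\delta^{-1}\sum_\la\mathrm{mult}_\la(Z)\,\varphi(\la)\geq(1-\e)^k\int\varphi\,T|_{B_y},$$
where the sum runs over the parameters just found.

\medskip

\emph{Step 3: integration over the slices.} By the area formula, $\langle[Z],\Phi\rangle$ is at least the integral of the above sums with respect to $y$. The same holds for $\Mis(n,m)$ when all the indices lie in $I$. Since the $T_j$ have continuous potentials, $\langle T,\Phi\rangle=\int(\int\varphi\,T|_{B_y})\,dy$. Fatou's lemma now gives \eqref{eq:local}.
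\end{proof}

\section{When the family is algebraic, or $k=1$}\label{sec:equi}

We keep the notation of \S\ref{sec:main}. Over an open set where lifts are chosen, $H_j$ is the divisor of a holomorphic function $s_j$. In type (A) we take $s_j=\Pi_\la(A_{j,t_j})$, where $\Pi_\la$ is a homogeneous form of degree $q_j$ defining $\Delta_j$. In type (B) we take $s_j=\det(A_{j,n_j},A_{j,m_j})$.

\begin{prop}\label{prop:algebraic}
If the marked family and the divisors $\Delta_j$ are algebraic, then $\delta^{-1}[Z]\to T$.
\end{prop}

\begin{proof}
The statement is local for the Zariski topology. So we may assume that $\La$ is a closed subvariety of some affine space, and that the lifts and the forms $\Pi_\la$ have regular coefficients. Let $\ell=\frac12\log(1+\norm\la^2)$ and $\Theta=(dd^c\ell)^{\dim\La-k}$.

The resultant of $\tilde f_\la$ is an invertible regular function. It follows that
$$\big|\log\|\tilde f_\la(\zeta)\|-d\log\norm\zeta\big|\leq C(1+\ell(\la))\quad\text{for all }\zeta\in\cc^2\setminus\set0.$$
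Hence $\abs g\leq C(1+\ell)$. By \eqref{eq:green},
\begin{equation}\label{eq:growth}
G_j\leq C(1+\ell),\qquad\log\abs{s_j}\leq\delta_jG_j+C(1+\ell).
\end{equation}

We use the following standard comparison. Let $u,u'$ be continuous psh functions on $\La$ with $u'-u\to+\infty$ at infinity, and let $S$ be a positive closed current of bidimension $(1,1)$. Then $\int dd^cu\wedge S\leq\int dd^cu'\wedge S$. Indeed, for large $t$, the function $\max(u+t,u')$ equals $u+t$ near a given compact set and equals $u'$ outside a larger one, so Stokes' theorem applies. Comparing with a multiple of $\ell$, we see that
$$\mathcal M(\e)=\int_\La\bigwedge_j(T_j+2\e\,dd^c\ell)\wedge\Theta$$
is finite. It is a polynomial in $\e$.

Fix $\e>0$, and take the times so large that $C/\delta_j\leq\e$ in \eqref{eq:growth}. For $t>0$ put
$$u_{j,t}=\max(\delta_j^{-1}\log\abs{s_j},\,G_j-t)\leq G_j+\e(1+\ell).$$
Comparing the $u_{j,t}$ with the $G_j+2\e\ell$, one at a time, we get $\int\bigwedge_jdd^cu_{j,t}\wedge\Theta\leq\mathcal M(\e)$.

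Consider a point at which $H_1\cap\dots\cap H_k$ has codimension $k$. Near this point every subfamily of the $H_j$ intersects properly, since each equation lowers the local dimension by at most one. Under this condition, $\bigwedge_jdd^c\log\abs{s_j}$ is well defined, is equal to the intersection cycle, and is continuous under decreasing limits of the potentials \cite[Chap.~III, \S4]{De}. Such points have full measure in $Z$. Letting $t\to\infty$, we obtain $\delta^{-1}\int[Z]\wedge\Theta\leq\mathcal M(\e)$. Therefore
\begin{equation}\label{eq:upper}
\limsup\delta^{-1}\int_\La[Z]\wedge\Theta\leq\int_\La T\wedge\Theta<\infty.
\end{equation}
Any cluster value $S$ of $\delta^{-1}[Z]$ dominates $T$ by Proposition \ref{prop:lower}. By \eqref{eq:upper} the positive current $S-T$ has zero mass, so $S=T$.
\end{proof}

In codimension $1$, the maximum principle takes the place of the global estimate \eqref{eq:upper}.

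\begin{prop}\label{prop:one}
In any holomorphic family, if $k=1$ and $T\neq0$, then $\delta^{-1}[Z]\to T$.
\end{prop}

\begin{proof}
We drop the index $j$. Let $B\Subset\La$ be a ball. By \eqref{eq:green}, $\delta^{-1}\log\abs s\leq G+C/\delta$ on $B$. A change of lifts modifies $\delta^{-1}\log\abs s-G$ by $O(1/\delta)$. We must show that this difference tends to $0$ in $L^1_{\rm loc}(B)$.

Let $u\leq G$ be a cluster value of $\delta^{-1}\log\abs s$. It is psh or identically $-\infty$. In the first case $dd^cu\geq dd^cG$ by Proposition \ref{prop:lower}, so $u-G$ is psh. By the maximum principle, either $u=G$ on $B$, or $u<G$ at every point of $B$. It is enough to exclude the second possibility when $B$ meets $\supp(T)$. The same dichotomy then propagates the convergence along chains of overlapping balls.

So assume that $u<G$ on $B$, and pick $\la_1\in B\cap\supp(T)$. In type (A), choose $\la_1$ so that $\Delta$ is a sum of disjoint graphs $b_i$, with multiplicities $q_i$, near $\la_1$. By Hartogs' lemma, along the subsequence under consideration we have $\delta^{-1}\log\abs s\leq G-c$ on a small closed ball $B_1$ centered at $\la_1$.

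Up to bounded factors, $e^{-\delta G}\abs s$ equals $\prod_i[F_t,b_i]^{q_i}$ in type (A), and $[F_n,F_m]$ in type (B). Since the graphs are disjoint and $B_1$ is connected, in both cases we get
$$[F_t,b]\leq e^{-c'd^t}\quad\text{on }B_1.$$
Here $b$ is one of the $b_i$ in type (A), while $t=n$ and $b=F_m$ in type (B). The derivatives of $F_t$ and $b$ are $O(M^t)$ for some constant $M$. Cauchy's estimates on balls of radius $cM^{-t}$ show that $F_t^*\omega-b^*\omega\to0$ uniformly near $\la_1$. But $d^{-t}b^*\omega\to0$ and $d^{-t}F_t^*\omega\to T$. This contradicts $\la_1\in\supp(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Propositions \ref{prop:algebraic} and \ref{prop:one} give (iii), by taking for $\Delta_j$ the graph of $b_j$. They also give the convergence of $\Per(n,m)$ in (i). The convergence of $\Mis(n,m)$ then follows from Theorem \ref{thm:main}, since $[\Mis(n,m)]\leq[\Per(n,m)]$.

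For (ii) we may pass to subsequences, so that each index $j$ falls in one of three cases. If $m_j\to\infty$ and $n_j-m_j\to\infty$, the condition is of type (B). If $m_j$ is constant, it is of type (A), where $\Delta_j$ is the graph of $F_{j,m_j}$. In these two cases $\delta(n_j,m_j)\sim\delta_j$.

In the remaining case $p=n_j-m_j$ is constant and $m_j\to\infty$. Let $\Delta_j$ be the divisor $\set{f_\la^p(z)=z}$ with its components contained in $E$ removed. These components are superattracting, hence of multiplicity $1$, so $\Delta_j$ has degree $d^p+1-e_j$. As $E$ is totally invariant, the graph of $F_{j,m_j}$ avoids $E$. So our equation is of type (A), with $t_j=m_j$ and weight $(d^p+1-e_j)d^{m_j}=\delta(n_j,m_j)$. The two propositions apply in all cases.
\end{proof}

No mass escapes to infinity in the algebraic case, so we can also count parameters globally.

\begin{cor}
If the marked family is algebraic and $k=\dim\La$, then as all the $m_j$ and $n_j-m_j$ tend to infinity,
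$$\#\Mis(n,m)=\Big(\int_\La T_1\wedge\dots\wedge T_k+o(1)\Big)d^{\abs n}.$$
\end{cor}

\begin{proof}
Cover $\La$ by finitely many non-empty affine open sets $\La_i$ as in the proof of Proposition \ref{prop:algebraic}. Each of them has full measure for $T$. By Theorem \ref{thm:main} and \eqref{eq:upper}, the formula holds for the points of $\Mis(n,m)$ lying in $\La_i$, and also for those lying in $\La_i\cap\La_1$. Hence only $o(d^{\abs n})$ points lie outside $\La_1$.
\end{proof}

\section{When the family is transcendental}\label{sec:example}

We now prove Theorem \ref{thm:example}. The construction uses itineraries of Liouville type. It is in the spirit of the counterexamples to the transcendental B\'ezout problem \cite{CS} and to Arnold's conjecture on intersection multiplicities \cite{Gi}.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $V=D(0,20)$ and $H(u)=u(1+u)^2(3-2u)/4$. Then $H(1)=1$ and $H(0)=H(-1)=H'(\pm1)=0$. For $\abs{t-100}<1$ and $v\in V^2$, consider the polynomial of degree $6$
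$$P_{t,v}(z)=(z^2+t)(1-z^2/R^2)^2+v_1H(z/R)+v_2H(-z/R).$$
The points $c_1=R$ and $c_2=-R$ are critical, with critical values $v_1$ and $v_2$.

As $R\to\infty$, $P_{t,v}$ converges to $z^2+t$ on bounded sets, uniformly in $(t,v)$. So for large $R$ it has two inverse branches $g_0:V\to D(10i,2)$ and $g_1:V\to D(-10i,2)$, whose difference quotients have modulus between $1/30$ and $1/10$. Let $\alpha_0,\alpha_1$ be their fixed points, and $\chi_0,\chi_1$ the multipliers of $P_{t,v}$ at these points. To an infinite word $\mathbf w$ in $\set{0,1}$ corresponds the point $z_{\mathbf w}=\lim g_{w_1}\circ\dots\circ g_{w_n}(0)$. It is holomorphic in $(t,v)$, and $\abs{z_{\mathbf w}}\leq12$.

Let $\mathbf w=0^{N_1}1\,0^{N_2}1\cdots$, where the $N_\nu$ are chosen below, and let $\mathbf w'$ be obtained by exchanging the two symbols. Put $\La=\set{\la=(t,s):\abs{t-100}<1,\ \abs s<1}$. For $\la\in\La$, the holomorphic self-map
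$$v\longmapsto(z_{\mathbf w}(t,v)+s,\ z_{\mathbf w'}(t,v)+s)$$
of $V^2$ has relatively compact image. So it has a unique fixed point $v(\la)$, which is holomorphic in $\la$. Our family is $f_\la=P_{t,v(\la)}$, with marked critical points $c_1$ and $c_2$. The constants below do not depend on the sequence $(N_\nu)$.

\medskip

Fix $\nu$, and put $N=N_\nu$ and $m=N_1+\dots+N_{\nu-1}+\nu$. Let $y$ be the point whose word consists of the first $m-1$ letters of $\mathbf w$ followed by $0^\infty$. Define $y'$ in the same way from $\mathbf w'$ and $1^\infty$. Then $f^{m-1}(y)=\alpha_0$ and $f^{m-1}(y')=\alpha_1$, and $f^{m-1}$ is locally univalent at $y$ and $y'$. So every transverse solution of $v_1=y$, $v_2=y'$ belongs to $\Mis((2m,2m),(m,m))$.

For $x\in g_1(V)$, the quotient $\chi_0^N(g_0^N(x)-\alpha_0)/(x-\alpha_0)$ is a product of factors $1+O(10^{-i})$, $0\leq i<N$, each of modulus between $1/3$ and $3$. It is therefore bounded above and below independently of $N$. The same holds with the symbols exchanged. Taking into account the first $m-1$ branches, we obtain
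$$z_{\mathbf w}-y=\chi_0^{-N}A,\qquad z_{\mathbf w'}-y'=\chi_1^{-N}A',$$
where $A$ and $A'$ are holomorphic on $\La$, and $\big|\log\abs A\big|+\big|\log\abs{A'}\big|\leq Cm$. The equations $v_1=y$, $v_2=y'$ become
$$s+\chi_0^{-N}A=0,\qquad s+\chi_1^{-N}A'=0.$$
Since $\abs{z_{\mathbf w}-y}\leq24\cdot10^{-N}$, for $N\geq2$ Rouch\'e's theorem shows that the first equation defines, with multiplicity $1$, a graph $s=s(t)$ contained in $\set{\abs s\leq1/2}$. On this graph the second equation reads $(\chi_0/\chi_1)^N=A/A'$, that is,
\begin{equation}\label{eq:many}
L(t)-\frac{h(t)}N\in\frac{2\pi i}N\mathbb Z,\qquad\text{where }L=\log\frac{\chi_0}{\chi_1}\text{ and }h=\log\frac A{A'}.
\end{equation}
By the Borel--Carath\'eodory inequality, a suitable branch of $h$ satisfies $\abs h\leq Cm$ for $\abs{t-100}\leq1/2$. When $R$ is large, $L$ is uniformly close to
$$L_0(t)=\log\frac{1+i\sqrt{4t-1}}{1-i\sqrt{4t-1}}.$$
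The number $L_0(100)$ is purely imaginary, and $L_0'(100)\neq0$. Suppose that $R$ and $N/m$ are large enough. Then $L-h/N$ is injective on a fixed small disk centered at $100$, and the image of this disk contains a fixed disk centered at $L_0(100)$. So \eqref{eq:many} has at least $cN$ simple solutions there.

We have found at least $cN_\nu$ points of $\Mis((2m,2m),(m,m))$ in the compact set $K=\set{\abs{t-100}\leq1/2,\ \abs s\leq1/2}$. Since $m$ depends only on $N_1,\dots,N_{\nu-1}$, we can choose the $N_\nu$ inductively so that $N_\nu/m$ is large and $cN_\nu\geq\Psi(m)$.
\end{proof}

\begin{thebibliography}{AGMV}

\bibitem[AGMV]{AGMV} M. Astorg, T. Gauthier, N. Mihalache, G. Vigny. \emph{Collet, Eckmann and the bifurcation measure.} Invent. Math. 217 (2019).

\bibitem[BH]{BH} F. Bianchi, Y. M. He. \emph{Dynamical regularization and the local geometry of bifurcation measures.} arXiv:2612.35111.

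\bibitem[BD]{BD} J.-Y. Briend, J. Duval. \emph{Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $\mathrm P^k(\mathbb C)$.} Publ. Math. IH\'ES 93 (2001).

\bibitem[BE]{BE} X. Buff, A. Epstein. \emph{Bifurcation measure and postcritically finite rational maps.} In Complex dynamics: families and friends, A K Peters, 2009.

\bibitem[CR]{CR} I. Chio, R. Roeder. \emph{Chromatic zeros on hierarchical lattices and equidistribution on parameter space.} arXiv:1904.02195.

\bibitem[CS]{CS} M. Cornalba, B. Shiffman. \emph{A counterexample to the ``transcendental Bezout problem''.} Ann. of Math. 96 (1972).

\bibitem[De]{De} J.-P. Demailly. \emph{Complex analytic and differential geometry.} Online book.

\bibitem[DGV]{DGV} H. De Th\'elin, T. Gauthier, G. Vigny. \emph{Parametric Lyapunov exponents.} Bull. Lond. Math. Soc. 53 (2021).

\bibitem[DNT]{DNT} T.-C. Dinh, V.-A. Nguyen, T. T. Truong. \emph{Equidistribution for meromorphic maps with dominant topological degree.} arXiv:1303.5992.

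\bibitem[Du1]{supports} R. Dujardin. \emph{The supports of higher bifurcation currents.} arXiv:1202.3249.

\bibitem[Du2]{survey} R. Dujardin. \emph{Bifurcation currents and equidistribution in parameter space.} arXiv:1111.3989.

\bibitem[DF]{DF} R. Dujardin, C. Favre. \emph{Distribution of rational maps with a preperiodic critical point.} Amer. J. Math. 130 (2008).

\bibitem[FG]{FG} C. Favre, T. Gauthier. \emph{Distribution of postcritically finite polynomials.} Israel J. Math. 209 (2015).

\bibitem[FLM]{FLM} A. Freire, A. Lopes, R. Ma\~n\'e. \emph{An invariant measure for rational maps.} Bol. Soc. Brasil. Mat. 14 (1983).

\bibitem[Ga]{Ga} T. Gauthier. \emph{Dynamical pairs with an absolutely continuous bifurcation measure.} arXiv:1810.02385.

\bibitem[GOV]{GOV} T. Gauthier, Y. Okuyama, G. Vigny. \emph{Hyperbolic components of rational maps: quantitative equidistribution and counting.} arXiv:1705.05276.

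\bibitem[GV1]{GV2} T. Gauthier, G. Vigny. \emph{Distribution of postcritically finite polynomials II: speed of convergence.} J. Mod. Dyn. 11 (2017).

\bibitem[GV2]{GV3} T. Gauthier, G. Vigny. \emph{Distribution of postcritically finite polynomials III: combinatorial continuity.} arXiv:1602.00925.

\bibitem[Gi]{Gi} W. Gignac. \emph{On the growth of local intersection multiplicities in holomorphic dynamics: a conjecture of Arnold.} Math. Res. Lett. 21 (2014).

\bibitem[H\"o]{Ho} L. H\"ormander. \emph{An introduction to complex analysis in several variables.} Third edition, North-Holland, 1990.

\bibitem[JX]{JX} Z. Ji, J. Xie. \emph{A proof of DAO.} arXiv:2612.28537.

\bibitem[Ly]{Ly} M. Lyubich. \emph{Entropy properties of rational endomorphisms of the Riemann sphere.} Ergodic Theory Dynam. Systems 3 (1983).

\bibitem[Ok]{Ok} Y. Okuyama. \emph{Equidistribution of rational functions having a superattracting periodic point towards the activity current and the bifurcation current.} arXiv:1408.2646.

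\bibitem[YZ]{YZ} X. Yuan, S.-W. Zhang. \emph{Adelic line bundles on quasi-projective varieties.} arXiv:2105.13587.

\end{thebibliography}

\end{document}
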